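\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{theorem}[Thm]{Theorem}
\newtheorem{proposition}[Thm]{Proposition}
\newtheorem{corollary}[Thm]{Corollary}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{definition}[Thm]{Definition}
\newtheorem{remarks}{Remarks}[section]

\newcommand{\pot}{\mathscr{V}}
\newcommand{\alg}{\mathscr{A}}
\newcommand{\af}{a_{\rm f}}
\newcommand{\at}{a_{\rm t}}
\newcommand{\Sf}{S_{\rm f}}
\newcommand{\Sbar}{S_{\rm b}}
\newcommand{\Pf}{\Psi_{\rm f}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}

\begin{document}

\title{The Coleman-De Luccia Formula for the
$\mathscr{P}(\varphi)_2$ Model on the De Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a false vacuum of the $\mathscr{P}(\varphi)_2$ model on the two-dimensional
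de Sitter space has the lifetime $\exp\bigl((B+o(1))/\hbar\bigr)$, where $B$ is the action of the
Coleman-De Luccia or Hawking-Moss instanton relative to that of the false vacuum. The result
concerns the unitary evolution in real time, without cut-offs. It holds for every radius of the
de Sitter space and requires no thin-wall approximation.
\end{abstract}

\section{Introduction}

The theory of the decay of a false vacuum, developed by Kobzarev, Okun and Voloshin \cite{KOV},
Coleman \cite{C} and Callan and Coleman \cite{CC} from ideas of Langer \cite{La}, is among the most
widely used non-perturbative results of quantum field theory. It predicts that a field sitting in a
local minimum of its potential escapes at a rate of order $\ee^{-B/\hbar}$, with $B$ the excess action
of a saddle point of the Euclidean functional integral. Coleman and De Luccia \cite{CDL} and Hawking
and Moss \cite{HM} carried the prescription over to de Sitter space, where the saddle point lives on a
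sphere, and in this form it underlies much of inflationary cosmology. Their formula was
obtained by analogy. A sphere has no infinite Euclidean time from which a rate could be
extracted, and the instanton does not approach the false vacuum anywhere. Physical arguments in
its support have been based on stochastic dynamics for light fields \cite{St,GS} and on the thermal
nature of the de Sitter vacuum \cite{GM,BW}.

To the best of our knowledge, the exponent $B$ has not been derived from the dynamics of any
relativistic quantum field theory, on flat or on curved space-time. Sharp results exist for finitely many degrees of
freedom \cite{Si2,HS}. For the $\mathscr{P}(\varphi)_2$ Hamiltonian with a spatial cut-off and a symmetric
double well, Aida \cite{Ai} bounded the level splitting from above in terms of an Agmon distance. For
lattice systems, Yin, Surace and Lucas \cite{YSL} bounded the lifetime of metastable states from
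below. These two results say that tunnelling is slow. They do not say that it takes place at the
predicted rate. Two-sided asymptotics are known for the stochastic quantization of the $\varphi^4_2$
model \cite{BDW}, but there time is an auxiliary parameter. The approach to equilibrium on de Sitter
space has been established to all orders of perturbation theory \cite{Ho}, which cannot see tunnelling.

In this work we prove the formula for the $\mathscr{P}(\varphi)_2$ model on a fixed two-dimensional
de Sitter space \cite{FHN,BJM}. Let $\Pf$ be the free vacuum vector centred at the false minimum, and let
$U(t)$ be the interacting evolution in the proper time of a geodesic observer. Theorem \ref{main} shows that, for
every $\delta>0$,
\[
 \lim_{\hbar\to0}\,\langle \Pf,U(t)\Pf\rangle=
 \begin{cases}
 1 & \text{if } |t|\le \ee^{(B-\delta)/\hbar}\,,\\
 0 & \text{if } |t|\ge \ee^{(B+\delta)/\hbar}\,,
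 \end{cases}
\]
and that the observer can detect the decay by a local measurement. The first line is proved by restricting the
functional integral to the basin of the false vacuum, in the spirit of \cite{La}. The second line is the
main issue.

For the second line we use the idea on which J\"akel and Mund \cite{JM} based their proof of the Haag-Kastler
axioms. The interacting theory has the \emph{same} wedge algebra as the free one, its boosts form the
\emph{modular group} of this algebra, and by finite speed of light the free time-zero algebras are
\emph{local} algebras of the interacting net. Classical configurations can therefore be created by local Weyl
operators, and modular theory bounds their weight in the vacuum by a Boltzmann factor. Together with a
property of the representations of $SO_0(1,2)$, this shows that a semiclassical state of not too large energy
gives the same answer in the remote past and in the remote future of the observer, if one tests for the false vacuum.
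By locality, the answer in the future depends only on the classical solution near the future tip of the
wedge, and likewise for the past. The past of one solution can be joined to the future of
any nearby solution. So the answer is constant along every path of configurations whose
energy stays below a threshold set by the waiting time. At the time $\ee^{B/\hbar}$ this threshold
reaches the action of the instanton, and the false vacuum becomes connected to states which lack the
energy to pass the test. At no point do we have to follow the quantum evolution for a long time.

\section{The Model and its Instantons}
\label{sec:model}

We take the radius of the de Sitter space
$\mathrm{dS}\doteq\{x\in\mathbb{R}^{1+2}\mid x_0^2-x_1^2-x_2^2=-1\}$ as the unit of
length\footnote{A radius $r$ amounts to replacing the potential $\pot$ by $r^2\pot$.} and use the conformal coordinates
\[
 x=\frac{(\sin\tau,\,\sin\theta,\,\cos\theta)}{\cos\tau}\;,\qquad |\tau|<\frac\pi2\;,\quad
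 \theta\in\mathbb{R}/2\pi\mathbb{Z}\;.
\]
The group $SO_0(1,2)$ acts smoothly on the closed strip $|\tau|\le\pi/2$. It is generated by the
rotations $R_0(\beta)$ of the circle $S^1\doteq\{\tau=0\}$ and the boosts $\Lambda_1(t)$, which preserve the wedge
\[
 W_1\doteq\{|\tau|+|\theta|<\pi/2\}\;.
\]
This wedge has the base $I_+\doteq W_1\cap S^1$ and the \emph{tips} $i^\pm$ at $(\tau,\theta)=(\pm\pi/2,0)$.
It is covered by the static coordinates $x=(\sinh t,\sinh\sigma,\cosh t)/\cosh\sigma$, in which the boosts
translate $t$. On $I_+$ one has $\partial_\sigma=\cos\theta\,\partial_\theta$. The double cones
\[
 \mathcal{O}_s\doteq\{|t|+|\sigma|<s\}
\]
exhaust $W_1$. In conformal coordinates their distance from $\partial W_1$ is of order $\ee^{-s}$.

Throughout, $\pot$ is a real polynomial of degree $n$ with a unique global minimum $\at$, normalised by
$\pot(\at)=0$, and $\af$ is another local minimum. We assume that both minima are non-degenerate and that no
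further local minimum has the value $\pot(\af)$. Any asymmetric quartic double well is an example.

\bigskip
Let $\mu_m$ be the Gaussian measure on the sphere $S^2$ with covariance $(-\nabla^2+m^2)^{-1}$. Normal ordering
refers to $\mu\doteq\mu_1$. The Euclidean field $\Phi$ of the model has the law
\[
 \dd\nu\doteq Z^{-1}\exp\Bigl(-\int_{S^2}{:}\mathscr{P}(\Phi){:}\Bigr)\dd\mu\;,
\]
where
\[
 \mathscr{P}(\lambda)\doteq\hbar^{-1}\mathscr{U}(\sqrt\hbar\,\lambda)\;,\qquad
 \mathscr{U}(\lambda)\doteq\pot(\lambda)-\tfrac12\lambda^2\;.
\]
We identify $S^1$ with the equator, write $\Theta$ for the reflection across it, and write $\varphi$ for the restriction
of $\Phi$ to it. The $L^2$-space of the law of $\varphi$ under $\mu$ is the Fock space $\mathcal{F}$ of the free field of
unit mass. It does not depend on $\hbar$. It carries the canonical momentum $\varpi$, the number operator $N$,
the generator $K$ of the rotations and the generator $L_\circ$ of the free boosts. The positive square roots of the
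densities of the laws of $\varphi$ under $\nu$ and $\mu_m$ are the interacting vacuum vector $\Omega$ and the
free vacuum vector $\Omega_m$ of mass $m$.

For real, smooth Cauchy data $z=(q,p)$ on $S^1$, the Weyl operator
\[
 T(z)\doteq\exp\bigl(i\hbar^{-1/2}(\varphi(p)-\varpi(q))\bigr)
\]
shifts $\sqrt\hbar\,(\varphi,\varpi)$ by $z$. We identify a number $a$ with the data $(a,0)$. The
one-particle norm on Cauchy data is equivalent to that of $H^{1/2}(S^1)\oplus H^{-1/2}(S^1)$.

We will use the following known facts. For $i.)$ and $ii.)$ see \cite{BJM}. For $iii.)$ and $iv.)$ see
Theorems 3.4, 4.1 and 4.3 of \cite{JM}, the last of which is due to Borchers and Buchholz \cite{BoB}.

\begin{theorem}[\cite{FHN,BJM,JM}]
\label{known}
\quad
\begin{itemize}
\item[$i.)$] (Dynamics). Let $V\doteq\int_{S^1}\cos\theta\,{:}\mathscr{P}(\varphi(\theta)){:}\,\dd\theta$. The sum
$L_\circ+V$ is essentially self-adjoint on $\mathscr{D}(L_\circ)\cap\mathscr{D}(V)$. Let $L$ be its closure. The
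operators $U(t)\doteq\ee^{itL}$ and the free rotations generate a unitary representation $U$ of $SO_0(1,2)$, which
leaves $\Omega$ invariant.
\item[$ii.)$] (Reconstruction). Under $\nu$, the fields in the two hemispheres are independent given $\varphi$.
For a bounded function $G$ of the field in a compact subset of the open upper hemisphere, put
$\Psi_G\doteq\mathbb{E}_\nu(G\mid\varphi)\,\Omega$. If $G_\beta$ arises from $G$ by a rotation of the sphere through a small,
suitably oriented angle $\beta$ about the axis through the end points of $I_+$, then
$\Psi_{G_\beta}=\ee^{-\beta L}\Psi_G$.
\item[$iii.)$] (Local Algebras). There is an isotonous, $U$-covariant net $\alg$ of von Neumann algebras on
wedges and double cones. The algebras $\mathscr{M}\doteq\alg(W_1)$ and $\alg(\mathcal{O}_s)$ coincide with the free ones:
they are generated by the Weyl operators whose data are supported in the base of the region.
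\item[$iv.)$] (Modular Structure). The vector $\Omega$ is cyclic and separating for $\mathscr{M}$, with modular operator
$\ee^{-2\pi L}$. The modular conjugation $J$ satisfies $JU(R_0(\beta))J=U(R_0(-\beta))$. The free vacuum
vectors $\Omega_m$ are cyclic for $\mathscr{M}$ as well.
\end{itemize}
\end{theorem}

We write $\alpha_g\doteq\operatorname{Ad}U(g)$ and $\alpha_t\doteq\operatorname{Ad}U(t)$. The dependence on $\hbar$ is
suppressed, and limits refer to $\hbar\to0$ unless stated otherwise.

\begin{definition}
The \emph{false vacuum} is the rotation invariant unit vector
\[
 \Pf\doteq T(\af)\,\Omega_m\;,\qquad m^2=\pot''(\af)\;.
\]
The \emph{Euclidean action} is
\[
 S(\xi)\doteq\int_{S^2}\tfrac12|\nabla\xi|^2+\pot(\xi)\;,\qquad \xi\in H^1(S^2)\;.
\]
Let $\Sf\doteq S(\af)$, and let $\Sbar$ be the infimum of $\max S$ over all continuous paths in $H^1(S^2)$ which lead from
$\af$ to the set $\{S<\Sf\}$. The \emph{bounce action} is
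\[
 B\doteq\Sbar-\Sf\;.
\]
\end{definition}

We call a function on $S^2$ \emph{axisymmetric} if it is invariant under the rotations about the axis through
the end points of $I_+$.

\begin{lemma}
\label{bounce}
The bounce action is positive and has the following properties:
\begin{itemize}
\item[$i.)$] (Symmetry). For every $c>\Sbar$ there is a piecewise linear path of smooth axisymmetric functions from
$\af$ to $\{S<\Sf\}$ on which $S<c$.
\item[$ii.)$] (Instanton). $\Sbar$ is the action of an axisymmetric solution of $\nabla^2\xi=\pot'(\xi)$.
\item[$iii.)$] (Basin). Let $\mathcal{B}$ be the connected component of $\af$ in $\{S<\Sbar\}$. Then $\af$ is the only
minimiser of $S$ on $\mathcal{B}$. For $c<\Sbar$, the sets $\{S\le c\}\cap\mathcal{B}$ and $\{S\le c\}\setminus\mathcal{B}$
are compact in $H^{-1}(S^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Hessian of $S$ at $\af$ is positive definite on $H^1$, so $B>0$. Sublevel sets of $S$ are bounded in $H^1$ and
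compact in $L^n$. As the gradient term is convex,
\begin{equation}
\label{segment}
 S\bigl((1-\lambda)\xi+\lambda\xi'\bigr)\le\max\{S(\xi),S(\xi')\}+C\|\xi-\xi'\|_{L^n}\;,\qquad 0\le\lambda\le1\;,
\end{equation}
for $\xi,\xi'$ in a given sublevel set.

Symmetric decreasing rearrangement on the sphere is a contraction in $L^n$, preserves $\int\pot(\xi)$ and does not
increase the Dirichlet integral \cite{Ba}. Apply it to a fine partition of an almost optimal path, approximate the
resulting functions in $H^1$ by smooth ones, and join them by segments. By \eqref{segment} this gives $i.)$.
Thus $\Sbar$ is also the mountain pass value in the axisymmetric subspace. The functional $S$ is coercive, and its
gradient is a compact perturbation of the identity. So it satisfies the Palais-Smale condition, and
the mountain pass theorem \cite{AR} gives $ii.)$.

By the definition of $\Sbar$ we have $S\ge\Sf$ on $\mathcal{B}$. A point $\xi$ of equality is a local minimiser of $S$, hence
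a smooth solution. We use the argument of \cite{CH}: by Bochner's formula, the second variation of $S$ in the
direction $|\nabla\xi|$ is at most
\[
 \int_{S^2}|\operatorname{Hess}\xi|^2+\pot''(\xi)|\nabla\xi|^2=-\int_{S^2}|\nabla\xi|^2\;.
\]
So $\xi$ is constant, and $\xi=\af$ by our assumption on $\pot$. Finally, let $\xi_j\to\xi$ in $H^{-1}$ within the
compact set $\{S\le c\}$. Then $\xi_j\to\xi$ in $L^n$, and by \eqref{segment} the points $\xi_j$ and $\xi$ eventually lie in
the same component of $\{S<\Sbar\}$. This proves $iii.)$.
\end{proof}

The solution in $ii.)$ is called a Hawking-Moss instanton if it is constant, and a Coleman-De Luccia
instanton otherwise.

\bigskip
From now on, a \emph{solution} is a smooth real solution on $\mathrm{dS}$ of the field equation
\begin{equation}
\label{wave}
 \partial_\tau^2\xi-\partial_\theta^2\xi+(\cos\tau)^{-2}\,\pot'(\xi)=0\;.
\end{equation}
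As $\pot$ is bounded from below, the energy estimate and Sobolev's inequality show that smooth data on $S^1$
determine a unique solution, which depends continuously on the data. The same holds on every circle $gS^1$, $g\in SO_0(1,2)$.
For a solution with data $z=(q,p)$ on $S^1$ we put $e\doteq\frac12p^2+\frac12q'^2+\pot(q)$ and
\[
 \mathcal{E}(\xi)\doteq2\pi\int_{I_+}e\,\cos\theta\,\dd\theta\;,\qquad
 \mathcal{Q}(z)\doteq2\pi\int_{S^1}e\,\cos\theta\,\dd\theta\;.
\]
Thus $\mathcal{E}$ is the energy in the wedge divided by the Hawking temperature. If $p=0$ and $q$ is the
restriction of an axisymmetric function $\xi_E$ on $S^2$, then
\begin{equation}
\label{E=S}
 \mathcal{E}(\xi)=S(\xi_E)\;.
\end{equation}
We say that two solutions \emph{agree near} $i^\pm$ if they coincide on the intersection of $W_1$ with a
neighbourhood of this point.

\begin{lemma}
\label{glue}
\quad
\begin{itemize}
\item[$i.)$] (Joining Past and Future). Let $\mathcal{E}(\xi)<c$. If the data of $\xi'$ are sufficiently close to those
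of $\xi$ in $C^\infty$, then there is a solution $\xi''$ with $\mathcal{E}(\xi'')<c$ which agrees with $\xi$ near $i^-$ and with
$\xi'$ near $i^+$.
\item[$ii.)$] (Changing the Wedge). If $\xi$ and $\xi'$ agree near $i^+$, then there are wedges $W_a$, $W_b$ with future
tip $i^+$ and a solution which equals $\xi$ on $W_a$ and $\xi'$ on $W_b$. The same holds for $i^-$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i.)$ we solve the wave equation sideways, as is customary in control theory \cite{Zu}. Let $\kappa(\tau)$ be smooth,
equal to $0$ for $\tau\le-\pi/8$ and to $1$ for $\tau\ge\pi/8$. The function $\tilde\xi=(1-\kappa)\xi+\kappa\xi'$
satisfies \eqref{wave} with a small right hand side $\rho$ supported in $|\tau|\le\pi/8$. Let
$\zeta\in C_0^\infty(-\frac\pi2,\frac\pi2)$ equal $(\cos\tau)^{-2}$ for $|\tau|\le3\pi/8$. Consider
\[
 \partial_\theta^2v-\partial_\tau^2v=\zeta(\tau)\bigl(\pot'(\tilde\xi+v)-\pot'(\tilde\xi)\bigr)+\rho
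\]
as an evolution equation in $\theta$, with vanishing data at $\theta=0$. For small $\rho$ it has a smooth, $C^1$-small
solution on $|\theta|\le2$, supported in $|\tau|\le\pi/8+|\theta|$. Within $W_1$ this support lies in $|\tau|\le5\pi/16$.
Hence $\tilde\xi+v$ solves \eqref{wave} on $W_1$ and has the required form near the tips. Its data on
$\overline{I_+}$ are smooth and close to those of $\xi$. Any smooth extension of these data to $S^1$ defines $\xi''$.

For $ii.)$ we use the coordinates $u=\tau-\theta$, $v=\tau+\theta$ on the universal cover. The wedges with future tip $i^+$ are
\[
 W(c)=\bigl\{c<u<\tfrac\pi2\,,\;-\pi-c<v<\tfrac\pi2\bigr\}\;,\qquad -\tfrac{3\pi}2<c<\tfrac\pi2\;.
\]
Choose $c$ so close to $\pi/2$ that $\xi=\xi'$ on $D=\{c<u,v<\pi/2\}$. Put $W_a=W(-\pi-c)$ and $W_b=W(c)$, so that
$W_a\cap W_b=D$. Write $W_a=gW_1$ and consider on $gS^1$ the arcs
\[
 I_a=\{c\le v\le\tfrac\pi2\}\;,\qquad I_b=\{u\ge c\,,\;v\ge-\pi-c\}\;.
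\]
They overlap in an arc of positive length contained in $\overline D$. Their union is not the whole circle, because
$-\pi-c>-3\pi/2$. So there is a solution with the data of $\xi$ on $I_a$ and those of $\xi'$ on $I_b$. It equals $\xi$ on
$W_a$, which is the domain of dependence of $I_a$, and hence it equals $\xi'$ on $D$. The remaining part
$W_b\cap\{v\le c\}$ of $W_b$ lies in the domain of dependence of $I_b$.
\end{proof}

\section{Matrix Coefficients}

An irreducible unitary representation of $SO_0(1,2)$ is trivial, tempered, or a member of the complementary
series, and the eigenvalues of $K$ in it are simple \cite{Bar}. Let $b_t$ be the M\"obius map of the circle
given by $\tan(b_t(\vartheta)/2)=\ee^t\tan(\vartheta/2)$. The complementary series with parameter
$0<\Delta<1/2$ acts on functions on the circle, the boosts being $f\mapsto(b_t')^\Delta f\circ b_t$. It has the
orthonormal basis
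\[
 e_k=c_k\ee^{ik\vartheta}\;,\qquad c_k^2=\prod_{j=0}^{|k|-1}\frac{j+\Delta}{j+1-\Delta}\;.
\]
Its spherical function is $\phi_\Delta(t)=\frac1{2\pi}\int(b_t')^\Delta\,\dd\vartheta$. Put $\Xi\doteq\phi_{1/2}$. By
$b_t'\ge\ee^{-|t|}$ and Jensen's inequality,
\begin{equation}
\label{spherical}
 \ee^{-\Delta|t|}\le\phi_\Delta(t)\le\Xi(t)^{2\Delta}\;.
\end{equation}
One has $\Xi(t)<1$ for $t\ne0$ and $\Xi(t)\le\ee^{-|t|/4}$ for large $|t|$. In a tempered representation, the
matrix elements of $U(t)$ between normalised eigenvectors of $K$ are bounded by $\Xi(t)$, see \cite{CHH}.

\begin{lemma}
\label{rep}
There is a constant $C$ such that the following holds in every unitary representation of $SO_0(1,2)$:
\begin{itemize}
\item[$i.)$] If $K\Psi=0$, then $\|(U(t)-1)\Psi\|^2\le C(1+|t|)\,\|(U(1)-1)\Psi\|^2$.
\item[$ii.)$] Let $M\ge2$ and $t\ge C\log M$. If $\chi$ and $\Psi$ lie in the spectral subspace $|K|\le M$, then
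\[
 \bigl|\langle\chi,(U(t)-U(-t))\Psi\rangle\bigr|\le C\sqrt{\frac{\log M}{t}}\;\|\chi\|\,\|\Psi\|\;.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By direct integral decomposition we may assume that the representation is irreducible and non-trivial. Property $i.)$ follows from
$\Xi(1)<1$ in the tempered case. For the complementary series, \eqref{spherical} gives
$1-\phi_\Delta(t)\le\Delta|t|$ and $1-\phi_\Delta(1)\ge c\Delta$.

Since $R_0(\pi)$ conjugates $\Lambda_1(t)$ into $\Lambda_1(-t)$, the compressions of $U(\pm t)$ to $\ker K$ coincide. For
$ii.)$ it therefore suffices to bound the Hilbert-Schmidt norm of the matrix $\langle e_k,U(\pm t)e_l\rangle$, $|k|,|l|\le M$,
with the entry $k=l=0$ omitted. In the tempered case this norm is at most $3M\,\Xi(t)$, which is sufficient. For the complementary series,
\[
 \langle e_k,U(t)e_l\rangle=\frac{c_l}{c_k}\int(b_t')^\Delta\,\ee^{ilb_t(\vartheta)-ik\vartheta}\,\frac{\dd\vartheta}{2\pi}\;.
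\]
From the definition of $b_t$ one finds $|\ee^{ib_t}+1|^2\le4\ee^{-t}b_t'$. The mean of $(b_t')^{\Delta+1/2}$ is at most one,
and $c_l/c_k\le\sqrt M$ for $l\ne0$. Replacing $\ee^{ilb_t}$ by $(-1)^l$, we get
\[
 |\langle e_k,U(t)e_l\rangle|\le c_l\,|\langle e_k,U(t)e_0\rangle|+2M^2\ee^{-t/2}\;.
\]
The same bound holds for $U(-t)$. Applying it once more, to the adjoint, and using $c_l\le1$, we obtain
\[
 |\langle e_k,U(\pm t)e_l\rangle|\le c_kc_l\,\phi_\Delta(t)+4M^2\ee^{-t/2}\;.
\]
For $k\ge1$ we have $c_k^2=\frac{\Delta}{k-\Delta}\prod_{j=1}^{k-1}\frac{j+\Delta}{j-\Delta}\le C\Delta k^{2\Delta-1}$. Thus
\[
 \sum_{|k|\le M}c_k^2\le CM^{2\Delta}\;,\qquad\sum_{0<|k|\le M}c_k^2\le C\Delta M^{2\Delta}\log M\;.
\]
The Hilbert-Schmidt norm is therefore at most
\[
 C\sqrt{\Delta\log M}\,M^{2\Delta}\ee^{-\Delta t/2}+CM^3\ee^{-t/2}\;.
\]
As $M^{2\Delta}\le\ee^{\Delta t/4}$ and $\sqrt\Delta\,\ee^{-\Delta t/4}\le Ct^{-1/2}$, the claim follows.
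\end{proof}

\section{The False Vacuum}

We first collect the Euclidean estimates. They are adaptations of standard arguments. We extend $S$ by
$+\infty$ to $H^{-1}(S^2)$.

\begin{lemma}
\label{laplace}
\quad
\begin{itemize}
\item[$i.)$] (Large Deviations). Under $\nu$, the field $\sqrt\hbar\,\Phi$ satisfies a large deviation principle in
$H^{-1}(S^2)$ with speed $1/\hbar$ and good rate function $S$.
\item[$ii.)$] (Laplace Method). Let $a\in\{\af,\at\}$ and $m^2=\pot''(a)$. Let $G\colon H^{-1}\to[0,1]$ be continuous and equal to $1$
near $a$. Assume that $a$ is the only minimiser of $S$ on $\operatorname{supp}G$. Then the law of
$\Phi-a/\sqrt\hbar$ under the normalised measure $G(\sqrt\hbar\,\Phi)\,\dd\nu$ converges to $\mu_m$ in total variation.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w_k\doteq\int_{S^2}{:}\Phi^k{:}$. By the large deviation principle for Wiener chaos \cite{Le,HW}, the variables
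$\bigl(\sqrt\hbar\,\Phi,(\hbar^{k/2}w_k)_{k\le n}\bigr)\in H^{-1}\times\mathbb{R}^n$ satisfy such a principle under $\mu$.
The good rate function equals $\frac12\int(|\nabla\xi|^2+\xi^2)$ at the points $\bigl(\xi,(\int\xi^k)_{k\le n}\bigr)$,
$\xi\in H^1$, and is infinite elsewhere.

Put $A=\hbar\int{:}\mathscr{P}(\Phi){:}$. If only the spherical harmonics of degree at most $\ell$ are kept in $\Phi$, then $A$
becomes bounded from below by $-C(1+\hbar\log\ell)^{n/2}$ and changes by at most $C\ell^{-c}$ in $L^2(\mu)$. Nelson's
hypercontractivity argument \cite{Si1} with $\ell=\ee^{s/\hbar}$ gives
\[
 \mu\bigl(A<-Cs^{n/2}\bigr)\le C\exp\bigl(-c\,\ee^{cs/\hbar}\bigr)\;,\qquad s\ge1\;.
\]
Hence $\int\ee^{-2A/\hbar}\dd\mu\le\ee^{C/\hbar}$. By Varadhan's lemma \cite[Section 4.3]{DZ} the above variables
satisfy the large deviation principle under $\nu$, with $S$ in place of the Gaussian action, and
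$\hbar\log Z\to0$. This implies $i.)$.

After the shift by $a/\sqrt\hbar$, the Cameron-Martin formula turns $Z\,\ee^{S(a)/\hbar}\,G\,\dd\nu$ into
\[
 G(a+\sqrt\hbar\,\Phi)\exp\Bigl(-\tfrac12(m^2-1)w_2-\sum_{k\ge3}\hbar^{k/2-1}\frac{\pot^{(k)}(a)}{k!}\,w_k\Bigr)\dd\mu\;.
\]
Let $w=\max_{3\le k\le n}|w_k|^{1/k}$ and $\eta>0$. The region $\sqrt\hbar\,w\ge\eta$ has exponentially small mass, by the
large deviation principle just proved and the assumption on $G$. On its complement the sum over $k\ge3$ is bounded by
$C\eta w^2$, and it tends to zero pointwise. By hypercontractivity, $\ee^{cw^2}\in L^1(\mu)$ for some $c>0$. The function
$\ee^{-(m^2-1)w_2/2}$ is proportional to $\dd\mu_m/\dd\mu$ and belongs to $L^p(\mu)$ for some $p>1$, because $m^2>0$.
For small $\eta$, H\"older's inequality and dominated convergence give $ii.)$.
\end{proof}

Convergence in total variation passes to the laws of $\varphi$ and implies convergence of the square roots of their
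densities. The choice $G=1$ therefore gives
\begin{equation}
\label{true}
 \|\Omega-T(\at)\Omega_m\|\to0\;,\qquad m^2=\pot''(\at)\;.
\end{equation}

\begin{proposition}
\label{survive}
For every $\delta>0$ one has $\|U(t)\Pf-\Pf\|\to0$, uniformly for $|t|\le\ee^{(B-\delta)/\hbar}$.
\end{proposition}

\begin{proof}
We may assume $\delta<B$. Put $c=\Sbar-\delta/2$. For $\xi\in H^1(S^2)$, let $\xi^\pm$ be the $\Theta$-invariant functions which agree with
$\xi$ on the upper and the lower hemisphere, respectively. Then
\begin{equation}
\label{halves}
 S(\xi)=\tfrac12S(\xi^+)+\tfrac12S(\xi^-)\;.
\end{equation}
Let $\mathcal{K}$ and $\mathcal{K}'$ consist of the $\Theta$-invariant elements of $\{S\le c\}\cap\mathcal{B}$ and
$\{S\le c\}\setminus\mathcal{B}$. These sets are compact by Lemma \ref{bounce}, and no element of $\mathcal{K}$ agrees with an
element of $\mathcal{K}'$ on the open upper hemisphere. By compactness there is a smooth function $\zeta$, supported in this
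open hemisphere and invariant under $R_0$, such that $\zeta\mathcal{K}$ and $\zeta\mathcal{K}'$ have a positive distance $3d$
in $H^{-1}$. Define
\[
 G(\xi)\doteq\gamma\bigl(\operatorname{dist}(\zeta\xi,\zeta\mathcal{K})\bigr)\;,
\]
where $0\le\gamma\le1$ is continuous, equal to $1$ on $[0,d]$ and to $0$ on $[2d,\infty)$. We evaluate $G$ at
$\sqrt\hbar\,\Phi$. The vector $\Psi_G$ is rotation invariant.

If $\xi\in H^1$ lies in the support of $G\cdot\Theta G$, then each of $\xi^\pm$ belongs to $\mathcal{K}$ or has action larger than
$c$. By \eqref{halves} and Lemma \ref{bounce} $iii.)$, the only minimiser of $S$ on this support is $\af$. By
conditional independence, $\Psi_G^2$ is the density of the law of $\varphi$ under $G\cdot\Theta G\,\dd\nu$. So Lemma
\ref{laplace} gives
\begin{equation}
\label{quasi}
 \|\Psi_G\|^2=\ee^{-(\Sf+o(1))/\hbar}\;,\qquad \Bigl\|\frac{\Psi_G}{\|\Psi_G\|}-\Pf\Bigr\|\to0\;.
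\end{equation}

Next, fix a small angle $\beta\ne0$ and let $D=G_\beta-G$. It depends only on the field in the upper hemisphere.
The rotation by $\beta$ moves the elements of the compact set $\mathcal{K}\cup\mathcal{K}'$ uniformly little. Hence, for
$\beta$ small enough, $D$ vanishes near every $\xi\in H^1$ with $S(\xi^+)\le c$. By \eqref{halves}, $S\ge c$ on the support of
$D\cdot\Theta D$. Theorem \ref{known} $ii.)$ and Lemma \ref{laplace} $i.)$ yield
\[
 \|(\ee^{-\beta L}-1)\Psi_G\|^2=\int D\cdot\Theta D\,\dd\nu\le\ee^{-(c-o(1))/\hbar}\;.
\]
Since $|\ee^{i\lambda}-1|\le C_\beta|\ee^{-\beta\lambda}-1|$ for real $\lambda$, it follows that
\[
 \|(U(1)-1)\Psi_G\|^2\le\ee^{-(B-\delta/2-o(1))/\hbar}\,\|\Psi_G\|^2\;.
\]
Now apply Lemma \ref{rep} $i.)$ and \eqref{quasi}.
\end{proof}

\section{Semiclassical States and Local Algebras}

\begin{definition}
A family of unit vectors $\Psi$, depending on $\hbar$, is \emph{concentrated at} the solution $\xi$ with data $z$ if
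\[
 \|\Psi-\ee^{i\gamma}T(z)\Psi_0\|\to0
\]
for some vector $\Psi_0$ independent of $\hbar$ and some phases $\gamma=\gamma(\hbar)$.
\end{definition}

This notion does not depend on the choice of the Cauchy circle. The proof follows Hepp \cite{He}.

\begin{proposition}
\label{hepp}
If $\Psi$ is concentrated at $\xi$ and $g\in SO_0(1,2)$, then $U(g)^{-1}\Psi$ is concentrated at $\xi\circ g$.
\end{proposition}

\begin{proof}
For rotations this is clear. The data $z_t=(q_t,p_t)$ of $\xi\circ\Lambda_1(t)$ satisfy
\[
 \dot q=p\cos\theta\;,\qquad\dot p=(q'\cos\theta)'-\pot'(q)\cos\theta\;.
\]
Taylor's formula gives
\begin{equation}
\label{taylor}
 T(z_t)^*\,V\,T(z_t)=\sum_{k=0}^n\hbar^{k/2-1}V_k(t)\;,
\end{equation}
where $V_k(t)\doteq\frac1{k!}\int\cos\theta\;\mathscr{U}^{(k)}(q_t)\,{:}\varphi^k{:}\,\dd\theta$ has square integrable kernels and is bounded
relative to $(N+1)^{k/2}$. Let a tilde denote conjugation by $\ee^{itL_\circ}$. The free boosts implement the above
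equations with $\pot'(q)$ replaced by $q$. Therefore, on $\bigcap_k\mathscr{D}(N^k)$,
\[
 i\partial_t\widetilde T(z_t)=\widetilde T(z_t)\bigl(\hbar^{-1/2}\widetilde V_1(t)+\text{a real number}\bigr)\;.
\]

Let $\Psi_0$ be a finite particle vector. The operator $\widetilde V_2(t)$ is bounded relative to $N+1$ and changes the
particle number by at most two. So the Dyson series for $i\partial_t\Psi_t=\widetilde V_2(t)\Psi_t$ converges in every
$\mathscr{D}(N^k)$ for $|t|\le t_0$, where $t_0$ depends only on a bound for $\|q_t\|_\infty$. The map $\Psi_0\mapsto\Psi_t$ is
isometric and independent of $\hbar$. With a suitable phase, the vector
$\Psi(t)=\ee^{i\gamma(t)}T(z_t)\ee^{-itL_\circ}\Psi_t$ satisfies
\[
 i\partial_t\bigl(\ee^{itL_\circ}\Psi(t)\bigr)=\ee^{itL_\circ}\bigl(V\Psi(t)+\rho(t)\bigr)\;,\qquad\|\rho(t)\|=O(\sqrt\hbar)\;,
\]
the remainder coming from the terms $k\ge3$ in \eqref{taylor}. Hence
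\[
 i\partial_t\langle\chi,\Psi(t)\rangle=\langle L\chi,\Psi(t)\rangle+\langle\chi,\rho(t)\rangle
\]
for $\chi\in\mathscr{D}(L_\circ)\cap\mathscr{D}(V)$. This is a core for $L$, so Duhamel's formula gives
$\|\ee^{-itL}\Psi(0)-\Psi(t)\|=O(\sqrt\hbar)$. The claim follows for $|t|\le t_0$ by density, and for all $t$ by iteration.
\end{proof}

It is convenient to write
\[
 \LL\doteq2\pi\hbar L\;,
\]
so that the modular operator is $\ee^{-\LL/\hbar}$. Let $\mathcal{N}$ be the ball of radius $\exp(-\hbar^{-3})$ around the identity
of $SO_0(1,2)$, with respect to a fixed Riemannian metric.

\begin{lemma}
\label{energy}
Let $z=(q,p)$ be smooth data, which may depend on $\hbar$. Assume that $q$ is bounded in $L^\infty$, that $q'\cos\theta$ and
$p\cos\theta$ are bounded in $H^{1/2}$, and that $\|z\|_{C^2}\le\exp(C\hbar^{-2})$. Then, for every fixed $\Psi_0\in\mathcal{F}$,
\begin{itemize}
\item[$i.)$] the spectral measure of $\LL-\mathcal{Q}(z)$ in the vector $T(z)\Psi_0$ concentrates at $0$;
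\item[$ii.)$] $\sup_{g\in\mathcal{N}}\|(U(g)-1)T(z)\Psi_0\|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By density we may take a finite particle vector $\Psi_0$ with smooth wave functions. On it, as in \eqref{taylor},
\begin{align*}
 T(z)^*LT(z)&=\frac{\mathcal{Q}(z)}{2\pi\hbar}+L_\circ+\sum_{k\ge2}\hbar^{k/2-1}V_k\\
 &\quad+\hbar^{-1/2}\Bigl(\varpi(p\cos\theta)+\varphi\bigl(\pot'(q)\cos\theta-(q'\cos\theta)'\bigr)\Bigr)\;.
\end{align*}
Thus $\|(\LL-\mathcal{Q}(z))T(z)\Psi_0\|=O(\sqrt\hbar)$. The same formula holds for the second boost generator, with $\sin\theta$ in
place of $\cos\theta$. So all three generators of $U$, applied to $T(z)\Psi_0$, give vectors of norm at most
$\exp(C'\hbar^{-2})$. This implies $ii.)$.
\end{proof}

To apply Lemma \ref{rep} we need a weak control of the angular momentum. We call a quantity \emph{negligible} if it is
$O(\ee^{-C/\hbar})$ for every $C$.

\begin{definition}
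A family of operators $A$ is \emph{regular} if $\|A\|\le\ee^{C/\hbar}$ for some $C$ and
\[
 \sup\bigl\{\|\alpha_{R_0(\beta)}(A)-A\|\;\big|\;|\beta|\le\exp(-\hbar^{-8})\bigr\}
\]
is negligible. A family of vectors is \emph{regular} if its component in the spectral subspace
$|K|>2\exp(\hbar^{-8})$ has negligible norm.
\end{definition}

Regular operators form a $*$-algebra. If $A$ is regular, then so are $A\Omega$ and $JA\Omega$, as one sees by
averaging over $\beta$. Regular operators are obtained by smoothing. We put
\[
 A^\flat\doteq\int\varrho(g)\,\alpha_g(A)\,\dd g\;,
\]
where $\varrho$ is a smooth probability density rescaled to $\mathcal{N}$. Then
\[
 \|\alpha_g(A^\flat)-A^\flat\|\le C\exp(\hbar^{-3})\operatorname{dist}(g,1)\,\|A\|\;.
\]
Conjugation by $\Lambda_1(t)$ expands small distances by at most $C\ee^{2|t|}$. So for a bounded family $A$,
\begin{equation}
\label{regular}
 \alpha_t(A^\flat)\ \text{ is regular, uniformly for }|t|\le\hbar^{-7}\;.
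\end{equation}
Finally, we write $f(\lambda)=\int\hat f(s)\ee^{is\lambda}\dd s$. If $f\in C_0^\infty(\mathbb{R})$ belongs to the Gevrey class of order $3/2$,
which contains cut-off functions, then
\begin{equation}
\label{gevrey}
 |\hat f(s+iy)|\le C\exp\bigl(y\max\operatorname{supp}f-\sqrt{|s|}\bigr)\;,\qquad y\ge0\;.
\end{equation}

The next result says that a classical solution is present in the vacuum with at least its Boltzmann weight.

\begin{proposition}
\label{dominate}
Let $\Psi$ be concentrated at $\xi$, and let $\varepsilon>0$. There is a regular family of vectors $\chi$ such that, for
small $\hbar$,
\[
 \|\chi\|^2\le\ee^{(\mathcal{E}(\xi)+\varepsilon)/\hbar}
\]
and
\[
 \bigl|\langle\Psi,A\Psi\rangle-\langle\chi,A\Omega\rangle\bigr|\le\varepsilon\|A\|\qquad\forall A\in\mathscr{M}\;.
\]
\end{proposition}

\begin{proof}
We may assume $\Psi=T(\at+y)\Psi_0$ with smooth data $y$. We first cut $y$ at the edges of the wedge. Let
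$\kappa_0\in C_0^\infty(-1,1)$ equal $1$ near $0$. Let $\kappa=\kappa_0(\hbar^2\sigma)$ on $I_+$ and $\kappa=0$ elsewhere on $S^1$,
and let $\check\kappa$ be its mirror image on the opposite half-circle.

If $\omega$ is the angle about the axis through the edges, then $(\sigma,\omega)$ are conformal coordinates on $S^2$. The function
$1-\kappa-\check\kappa$ is the trace of $1-\kappa_0(\hbar^2\sigma)$, and $\partial_\sigma\kappa$ is the trace of
$\hbar^2\kappa_0'(\hbar^2\sigma)\cos^2(\omega/2)$. Both extensions are $O(\hbar)$ in $H^1(S^2)$, so both traces are $O(\hbar)$
in $H^{1/2}(S^1)$. Moreover, $\kappa\cos\theta$ is bounded in $H^1(S^1)$. It follows that
$T\bigl((1-\kappa-\check\kappa)y\bigr)\to1$ strongly, and that Lemma \ref{energy} applies to the data $\at+\kappa y$. Since
$\int|\partial_\sigma\kappa|^2\dd\sigma\to0$ and $\pot(\at)=0$, we also have
\begin{equation}
\label{charge}
 \mathcal{Q}(\at+\kappa y)\to\mathcal{E}(\xi)\;.
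\end{equation}
The unitary $T(\check\kappa y)$ commutes with $\mathscr{M}$. Hence, on $\mathscr{M}$, we may replace $\Psi$ by
$T(\kappa y)T(\at)\Psi_0$.

Let $m^2=\pot''(\at)$. By cyclicity we may further replace $\Psi_0$, with an arbitrarily small error, by a unit vector
$A_0\Omega_m$. Here $A_0$ is a fixed operator in one of the free algebras $\alg(\mathcal{O}_s)$. Put
\[
 A_1\doteq T(\kappa y)\,T(\at)A_0T(\at)^*\in\alg(\mathcal{O}_{\hbar^{-2}})\;.
\]
By \eqref{true}, the vector obtained so far differs by $o(1)$ from $A_1\Omega$. For small $\hbar$ and $g\in\mathcal{N}$ we have
$g\mathcal{O}_{\hbar^{-2}}\subset W_1$, so that $A_1^\flat\in\mathscr{M}$. Let $0\le f\le1$ be a Gevrey cut-off function which
equals $1$ near $\mathcal{E}(\xi)$ and vanishes beyond $\mathcal{E}(\xi)+\varepsilon/2$. Lemma \ref{energy} and \eqref{charge} give
\[
 \|f(\LL)A_1^\flat\Omega-A_1\Omega\|\to0\;.
\]

Now define
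\[
 A_2\doteq\int\hat f\Bigl(s+\frac i{2\hbar}\Bigr)\,\alpha_{2\pi\hbar s}(A_1^\flat)\,\dd s\in\mathscr{M}\;.
\]
By \eqref{gevrey}, $\|A_2\|\le C\ee^{(\mathcal{E}(\xi)+\varepsilon/2)/2\hbar}$. The part $|s|>\hbar^{-6}$ of the integral is negligible, so
$A_2$ is regular by \eqref{regular}. As $A_2\Omega=\ee^{\LL/2\hbar}f(\LL)A_1^\flat\Omega$, modular theory gives
\[
 f(\LL)A_1^\flat\Omega=\ee^{-\LL/2\hbar}A_2\Omega=A'\Omega\;,\qquad A'\doteq JA_2^*J\in\mathscr{M}'\;.
\]
The vector $\chi\doteq A'^*A'\Omega=JA_2A_2^*\Omega$ is regular and has norm at most $C\|A_2\|$. It satisfies
$\langle\chi,A\Omega\rangle=\langle A'\Omega,AA'\Omega\rangle$ for $A\in\mathscr{M}$.
\end{proof}

We also need a local test which the false vacuum passes, and which the true vacuum passes only with
probability about $\ee^{-\Sf/\hbar}$. A measurement of the field at one time will not do in general, because a fluctuation
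of short duration can be much more probable. We measure instead the work gained by displacing the field towards $\at$,
and average it over time. The estimate in $ii.)$ below is a modular version of the bounds on work known from
statistical mechanics \cite{Ja}.

Fix a probability density $k$ on $\mathbb{R}$ with $k(t)\le C\ee^{-\sqrt{|t|}}$ whose Fourier transform is supported in
$[-1,1]$. By \eqref{gevrey} one can take $k=|\hat f|^2$ for a suitable $f$.

\begin{proposition}
\label{test}
For every $\varepsilon>0$ there are a number $s_0$ independent of $\hbar$, a bounded family $Y\in\alg(\mathcal{O}_{s_0})$ and
operators $0\le P\le1$ with the following properties:
\begin{itemize}
\item[$i.)$] (False Vacuum). One has $\|(Y-1)\Pf\|+\|(Y^*-1)\Pf\|\to0$ and $\sup_t\|(Y-P)U(t)\Pf\|\to0$.
\item[$ii.)$] (True Vacuum). Let $h\colon\mathbb{R}\to[0,1]$ be smooth and vanish on a neighbourhood of $(-\infty,0]$. Put
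\begin{equation}
\label{X}
 X\doteq\int_{|t|\le\hbar^{-6}}\hbar^2k(\hbar^2t)\,\alpha_t(\Re Y)\,\dd t\;,\qquad F\doteq h(X)\;.
\end{equation}
Then $F$ is regular. For small $\hbar$ it belongs to $\alg(\mathcal{O}_{2\hbar^{-6}})$ and satisfies
\[
 \|F\Omega\|^2\le C\,\ee^{-(\Sf-\varepsilon)/\hbar}\;.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $y=\bigl((\at-\af)\kappa_0(\sigma/s_1),0\bigr)$ on $I_+$ and $y=0$ elsewhere, with $\kappa_0$ as in the previous proof. As
$s_1\to\infty$, the number $\lambda_0\doteq\mathcal{Q}(\af+y)$ tends to $-\Sf$. Fix $s_1$ such that $\lambda_0<-\Sf+\varepsilon$.
Choose $f\in C_0^\infty(-\infty,-\Sf+\varepsilon)$ with $0\le f\le1$ and $f(\lambda_0)=1$. With the contraction
$u\doteq T(y)^\flat$ we define
\[
 P\doteq u^*f(\LL)u\;,\qquad Y\doteq\int_{|s|\le1/\hbar}\hat f(s)\,u^*\alpha_{2\pi\hbar s}(u)\,\dd s\;.
\]
For small $\hbar$, both $u$ and $Y$ belong to $\alg(\mathcal{O}_{s_0})$ with $s_0=s_1+8$. Since
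$u^*\alpha_{2\pi\hbar s}(u)=u^*\ee^{is\LL}u\,\ee^{-is\LL}$, every vector $\Psi$ satisfies
\begin{equation}
\label{YP}
 \|(Y-P)\Psi\|\le\int|\hat f(s)|\,\|(\ee^{-is\LL}-1)\Psi\|\,\dd s+o(1)\|\Psi\|\;.
\end{equation}

By Lemma \ref{energy} $ii.)$, the vectors $\Pf$ and $T(y)\Pf$ are asymptotically invariant under $\mathcal{N}$. Therefore
$u\Pf-T(y)\Pf\to0$ and $u^*T(y)\Pf-\Pf\to0$. By Lemma \ref{energy} $i.)$, the operator $\LL$ concentrates at $0$ in
$\Pf$ and at $\lambda_0$ in $T(y)\Pf$. So $u^*\alpha_{2\pi\hbar s}(u)$ and its adjoint act on $\Pf$ asymptotically as
$\ee^{\pm is\lambda_0}$. Together with \eqref{YP} this proves $i.)$.

The localization of $F$ follows from covariance. Smooth functions are operator Lipschitz on bounded sets of
self-adjoint operators, so regularity follows from \eqref{regular}. Let $X_1$ be given by \eqref{X} with the integral
extended over $\mathbb{R}$. Then $X_1-X$ and $h(X_1)-F$ are negligible, and the spectrum of $X_1$ with respect to the group
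$\alpha_t$ lies in $[-\hbar^2,\hbar^2]$.

Let $\eta>0$ be such that $h=0$ on $(-\infty,2\eta]$, and let $C_0>2\eta$ bound $\|X_1\|$. Let $\mathfrak{p}$ be the Bernstein
polynomial of degree $\lfloor\hbar^{-2}\rfloor$ on $[-C_0,C_0]$ for the indicator function of $[3\eta/2,C_0]$. Then
$0\le\mathfrak{p}\le1$ on this interval. By Hoeffding's inequality, $\mathfrak{p}$ is negligible on $[-C_0,\eta]$ and
$1-\mathfrak{p}$ is negligible on $[2\eta,C_0]$. For $A\doteq\mathfrak{p}(X_1)\in\mathscr{M}$ it follows that
$\|h(X_1)\Omega\|\le2\|A\Omega\|$ and
\begin{equation}
\label{lower}
 \langle A\Omega,X_1A\Omega\rangle\ge\eta\,\|A\Omega\|^2-\text{negligible}\;.
\end{equation}

Spectra add under multiplication, so the vectors $\alpha_t(A)\Omega$ lie in the spectral subspace $|L|\le1$. On this subspace
$Y-P$ is $o(1)$ in norm, by \eqref{YP}. Moreover, $u\,\alpha_t(A)$ is a contraction in $\mathscr{M}$, and
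$f(\LL)\le\ee^{-(\Sf-\varepsilon)/\hbar}\,\ee^{-\LL/\hbar}$. Hence, by modular theory,
\begin{align*}
 \langle\alpha_t(A)\Omega,P\,\alpha_t(A)\Omega\rangle
 &\le\ee^{-(\Sf-\varepsilon)/\hbar}\,\bigl\|\ee^{-\LL/2\hbar}u\,\alpha_t(A)\Omega\bigr\|^2\\
 &=\ee^{-(\Sf-\varepsilon)/\hbar}\,\|\alpha_t(A)u^*\Omega\|^2\le\ee^{-(\Sf-\varepsilon)/\hbar}\;.
\end{align*}
Averaging over $t$ gives
\[
 \langle A\Omega,X_1A\Omega\rangle\le o(1)\|A\Omega\|^2+\ee^{-(\Sf-\varepsilon)/\hbar}\;.
\]
Comparison with \eqref{lower} proves $ii.)$.
\end{proof}

\section{The Coleman-De Luccia Formula}

We now come to the main result. Recall that the potential is subject only to the assumptions made
in Section \ref{sec:model}.

\begin{theorem}
\label{main}
Let $\delta>0$. As $\hbar\to0$, the false vacuum has the following properties:
\begin{itemize}
\item[$i.)$] {\em (Survival).} Uniformly for $|t|\le\ee^{(B-\delta)/\hbar}$,
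\[
 \|U(t)\Pf-\Pf\|\to0\;.
\]
\item[$ii.)$] {\em (Decay).} Uniformly for $|t|\ge\ee^{(B+\delta)/\hbar}$,
\[
 \langle\Pf,U(t)\Pf\rangle\to0\;.
\]
\item[$iii.)$] {\em (Local Detection).} There are a double cone $\mathcal{O}\subset W_1$, independent of $\hbar$, and projections
$E\in\alg(\mathcal{O})$, independent of $t$, such that $\langle\Pf,\alpha_t(E)\Pf\rangle$ tends to $1$ uniformly in the first
range of times and to $0$ uniformly in the second.
\end{itemize}
\end{theorem}

\begin{proof}
Property $i.)$, \emph{survival}, is Proposition \ref{survive}.

We turn to property $iii.)$, \emph{local detection}. Put $c=\Sbar+\delta/2$. By Lemma \ref{bounce} $i.)$ and \eqref{E=S}, there
is a path of solutions $\xi_\lambda$, $0\le\lambda\le1$, whose data are continuous in $C^\infty$, such that
\[
 \xi_0=\af\;,\qquad\mathcal{E}(\xi_\lambda)<c\;,\qquad\mathcal{E}(\xi_1)<\Sf\;.
\]
Fix $\varepsilon>0$ with $2\varepsilon<\min\{\delta/2,\;\Sf-\mathcal{E}(\xi_1)\}$, and take $Y$, $P$, $X$ and $F=h(X)$ from Proposition
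\ref{test}. Let $t=t(\hbar)\ge\ee^{(B+\delta)/\hbar}$ be arbitrary. We say that a solution $\xi$ has the property $(\pm)$ if
\[
 \langle\Psi,\alpha_{\pm t}(F)\Psi\rangle\to0
\]
for every family $\Psi$ concentrated at $\xi$. We make three observations.

\medskip
$a.)$ \emph{The solution $\xi_1$ has both properties.} Apply Proposition \ref{dominate} with an arbitrary
$\varepsilon'\le\varepsilon$. Up to $\varepsilon'$, the expectation value equals $\langle\chi,U(\pm t)F\Omega\rangle$, and
\[
 \|\chi\|^2\,\|F\Omega\|^2\le C\,\ee^{(\mathcal{E}(\xi_1)-\Sf+2\varepsilon)/\hbar}\to0\;.
\]

\medskip
$b.)$ \emph{If $\mathcal{E}(\xi)<c$, then $(+)$ and $(-)$ are equivalent for $\xi$.} Apply Proposition \ref{dominate} in the same way. Up to
$2\varepsilon'$, the difference of the two expectation values equals $\langle\chi,(U(t)-U(-t))F\Omega\rangle$. Both $\chi$ and $F\Omega$ are
regular, and their norms are at most $\ee^{C/\hbar}$. With a negligible error we may therefore project them onto
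$|K|\le M\doteq2\exp(\hbar^{-8})$. By Lemma \ref{rep} $ii.)$, the squared modulus of what remains is at most
\[
 C\,\frac{\log M}{t}\;\ee^{(c-\Sf+2\varepsilon)/\hbar}\le C\,\hbar^{-8}\,\ee^{(2\varepsilon-\delta/2)/\hbar}\to0\;.
\]

\medskip
$c.)$ \emph{If $\xi$ has the property $(\pm)$ and $\xi'$ agrees with $\xi$ near $i^\pm$, then $\xi'$ has the property $(\pm)$.}
We treat the upper sign. By Lemma \ref{glue} $ii.)$ we may assume that $\xi=\xi'$ on a whole wedge $W=gW_1$ with future tip $i^+$.
The operator $\alpha_t(F)$ is localized in $\Lambda_1(t)\mathcal{O}_{2\hbar^{-6}}$. Since $t-2\hbar^{-6}\to\infty$, these double cones shrink to
$i^+$ within $W_1$, and they lie in $W$ for small $\hbar$. Thus $\alpha_t(F)\in\alg(W)$.

Let $z$ and $z'$ be the data of $\xi\circ g$ and $\xi'\circ g$. If $\Psi'$ is concentrated at $\xi'$, then by Proposition
\ref{hepp} it equals $U(g)T(z')\Psi_0$, up to a phase and an error $o(1)$, for a fixed vector $\Psi_0$. By the same proposition,
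$\Psi\doteq U(g)T(z)\Psi_0$ is concentrated at $\xi$. As $z'-z$ vanishes on $I_+$, the unitary $T(z'-z)$ commutes with $\mathscr{M}$. So
the states induced by $\Psi$ and $\Psi'$ on $\alg(W)=\alpha_g(\mathscr{M})$ differ by $o(1)$ in norm. This proves $c.)$.

\medskip
Now let $\lambda\in[0,1]$. For $\lambda'$ close to $\lambda$, Lemma \ref{glue} $i.)$ provides a solution $\xi''$ with
$\mathcal{E}(\xi'')<c$ which agrees with $\xi_\lambda$ near $i^-$ and with $\xi_{\lambda'}$ near $i^+$. By $b.)$ and $c.)$,
\begin{align*}
 \xi_\lambda\text{ has }(+)&\iff\xi_\lambda\text{ has }(-)\iff\xi''\text{ has }(-)\\
 &\iff\xi''\text{ has }(+)\iff\xi_{\lambda'}\text{ has }(+)\;.
\end{align*}
The set of $\lambda$ for which $\xi_\lambda$ has $(+)$ is thus open and closed. By $a.)$ it is all of $[0,1]$. In
particular, $\xi_0=\af$ has both properties, so that
\[
 \langle\Pf,\alpha_{\pm t}(h(X))\Pf\rangle\to0\;.
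\]

This holds for every admissible $h$, and $X$ is bounded. Hence
\[
 \limsup\,\langle\Pf,\alpha_{\pm t}(X)\Pf\rangle\le0\;.
\]
By Proposition \ref{survive}, $\Pf$ is asymptotically invariant over the times which occur in \eqref{X}. So $X$ may be
replaced by $\Re Y$, and then by $P$, in view of Proposition \ref{test} $i.)$. As $0\le P\le1$, we obtain
$\|PU(\mp t)\Pf\|\to0$, and consequently
\[
 \|Y\,U(\mp t)\Pf\|\to0\;.
\]
On the other hand, $Y^*Y\Pf-\Pf\to0$. Let $E\in\alg(\mathcal{O}_{s_0})$ be the spectral projection of $Y^*Y$ for the interval
$[1/2,\infty)$. Then
\begin{equation}
\label{final}
 \|E\Pf-\Pf\|\to0\;,\qquad\|E\,U(\mp t)\Pf\|\to0\;.
\end{equation}
The function $t(\hbar)$ was arbitrary, so the second limit is uniform. Together with $i.)$ this proves $iii.)$.

Property $ii.)$, \emph{decay}, follows at once from \eqref{final}.
\end{proof}

The decay rate can also be read off from the representation of the Lorentz group.

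\begin{corollary}
Let $\delta>0$. Up to an error which tends to zero in norm, $\Pf$ lies in the part of $U$ formed by the
complementary series representations with
\[
 \ee^{-(B+\delta)/\hbar}\le\Delta\le\ee^{-(B-\delta)/\hbar}\;.
\]
\end{corollary}

\begin{proof}
Since $\Pf$ is rotation invariant, $\langle\Pf,U(t)\Pf\rangle$ is an average of spherical functions. By
\eqref{spherical} and Theorem \ref{main} $i.)$ at $t=\ee^{(B-\delta/2)/\hbar}$, the weight of the tempered representations and of those with
larger $\Delta$ tends to zero. By \eqref{spherical} and Theorem \ref{main} $ii.)$ at $t=\ee^{(B+\delta/2)/\hbar}$, so does the weight of
the trivial representation and of those with smaller $\Delta$.
\end{proof}

\begin{remarks}
\quad
\begin{itemize}
\item[$i.)$] The survival estimate involves all Euclidean configurations, and thereby all tunnelling processes. The decay
estimate involves only classical motion over the energy barrier in a wedge. The two match because of Lemma \ref{bounce}
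$i.)$ and \eqref{E=S}: the instanton can be oriented so that it is static in the wedge. The interpretation of de Sitter
instantons in terms of thermal activation goes back to the physics literature, see \cite{GM,BW}.
\item[$ii.)$] The instanton need not be unique or non-degenerate, and the potential may have any number of wells.
\item[$iii.)$] The projection $E$ tests a macroscopic property. It is built from the operator $Y$, which asks whether a
local displacement of the field towards $\at$ releases the latent energy of the false vacuum. This energy is of order $1/\hbar$.
\end{itemize}
\end{remarks}

\section{Summary}

Coleman and De Luccia in 1980, and Hawking and Moss in 1982, proposed that the lifetime of a false vacuum on de Sitter space
is governed by the action of a saddle point on the sphere. We have proved this for the $\mathscr{P}(\varphi)_2$ model,
with matching upper and lower bounds on the exponent. The input from the quantum theory is the Euclidean
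construction of \cite{FHN,BJM} and the description of the interacting net given in \cite{JM}, in which the free
local algebras are kept and the dynamics is modular.

The result has the following limits. The space-time is two-dimensional and fixed, so the gravitational back-reaction
included in \cite{CDL} is absent. We have determined the exponent of the lifetime, but not the prefactor
predicted in \cite{CC}. And we have shown when the false vacuum is left, but we have not identified the state which
follows it.

\end{document}
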